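\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\newtheorem*{introA}{Corollary \ref{cor:depth}}
\newtheorem*{introB}{Theorem \ref{thm:main}}
\newtheorem*{introC}{Corollary \ref{cor:hyp}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem*{guide}{Guide for the reader}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\len}{\operatorname{len}}

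\title{Depth of free-by-cyclic groups under measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the lamination depth of a free group automorphism is a measure equivalence invariant of its mapping torus. More precisely, we partition the generic leaves of each attracting lamination into blocks, and show that any measure equivalence coupling matches the blocks of the two monodromies. This extends the group invariance of the lamination poset and the commensurability invariance of depth, due to Dowdall, Guerch, Gupta, Mutanguha and Uyanik. As an application, hyperbolic free-by-cyclic groups fall into infinitely many measure equivalence classes.
\end{abstract}

\section{Introduction}

An outer automorphism $\phi$ of a finitely generated nontrivial free group $F$ determines the free-by-cyclic group $M(\phi)=F\rtimes_\phi\ZZ$. One group often arises from many different monodromies, so one asks which dynamical features of $\phi$ belong to $M(\phi)$, and how coarse an equivalence relation they survive. Growth type and the degree of polynomial growth are quasi-isometry invariants \cite{Mac,Mut24}, and so is being atoroidal \cite{Bri}. Irreducibility is a group invariant \cite{Mut21}.

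Bestvina--Feighn--Handel \cite{BFH} associate to $\phi$ a finite set of attracting laminations. Their $\phi$-orbits form a poset $\cL^+_\phi$ under inclusion, and the \emph{depth} $\delta(\phi)$ is the largest size of a chain in it. Dowdall, Guerch, Gupta, Mutanguha and Uyanik proved that $\cL^+_\phi$ is a group invariant of $M(\phi)$ and that $\delta(\phi)$ is a commensurability invariant \cite[Theorem 6.3 and Corollary 5.7]{DGGMU}. We replace commensurability by Gromov's measure equivalence.

\begin{introA}
If $M(\phi)$ and $M(\psi)$ are measure equivalent, then $\delta(\phi)=\delta(\psi)$.
\end{introA}

This applies when the two groups are lattices in one locally compact second countable group, and in particular when they act properly and cocompactly by isometries on one proper metric space. It also applies when they have stably orbit equivalent free probability measure preserving actions. See \cite{Fur} for background.

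The poset $\cL^+_\phi$ already changes on passing to finite index subgroups, so we work with a finer object. In \S\ref{sec:blocks} we partition the generic leaves in $\partial^2F$ into \emph{blocks}. The group $M(\phi)$ acts on the set $\cC(\phi)$ of blocks with orbit set $\cL^+_\phi$, and each block $C$ has a finitely generated stabilizer $H(C)$. The \emph{height} of an element of $\cL^+_\phi$, or of one of its blocks, is the largest size of a chain with that element on top.

\begin{introB}
Let $\Omega$ be a measure equivalence coupling of $M(\phi)$ and $M(\psi)$. There is a canonical equivariant measurable family of bijections $\beta_\omega\colon\cC(\phi)\to\cC(\psi)$, $\omega\in\Omega$, such that:
\begin{enumerate}
\item $H(C)$ is measure equivalent to $H(\beta_\omega C)$;
\item $\beta_\omega$ preserves height; and
\item if $\beta_\omega$ matches a block of $\Lambda$ with a block of $\Lambda'$, then for each $\Lambda_1<\Lambda$ it matches a block of $\Lambda_1$ with a block of some $\Lambda_1'<\Lambda'$, and symmetrically.
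\end{enumerate}
\end{introB}

For the coupling defined by an isomorphism, this recovers the order-isomorphism $\cL^+_\phi\cong\cL^+_\psi$ of \cite{DGGMU}. All $\ell^2$-Betti numbers of free-by-cyclic groups vanish, so they cannot separate these groups up to measure equivalence. Depth can.

\begin{introC}
Hyperbolic free-by-cyclic groups fall into infinitely many measure equivalence classes. If two of them are measure equivalent and one has irreducible monodromy, then so does the other.
\end{introC}

It is also asserted in \cite[Corollary 6.4]{DGGMU} that the \emph{depth spectrum}, the set of sizes of maximal chains, is a commensurability invariant. That assertion does not extend to our setting: Example~\ref{ex:spectrum} shows that it fails for a subgroup of index two. The depth and poset theorems of \cite{DGGMU} are not affected.

\subsection{Contrasting the 3-manifold setting}

Suppose that $\phi$ comes from a homeomorphism of a punctured surface. The blocks then correspond to the lifts of the hyperbolic pieces of the mapping torus to its universal cover, and the groups $H(C)$ are the groups of those pieces. This case shows how much coarser measure equivalence is than commensurability. All cusped hyperbolic $3$-manifold groups are measure equivalent, being lattices in $\operatorname{Isom}(\mathbb H^3)$, whereas they are quasi-isometric only when commensurable \cite{Sch}.

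The depth of such a $\phi$ is at most one. For nested laminations there is no geometric decomposition to appeal to, and the groups $H(C)$ are only $\ell^2$-acyclic relative to subgroups that sit at lower heights.

\subsection{Sketch of key ideas}

The known invariance proofs \cite{Mut21,DGGMU} use a consequence of Feighn--Handel's work \cite{FH}: a free-by-cyclic subgroup of $M(\phi)$ meets $F$ in a finitely generated group, because its Euler characteristic vanishes. A coupling turns subgroups into equivalence relations, and the projection to $\ZZ$ into a cocycle that may not be integrable. So we need a substitute.

Ours is Proposition~\ref{prop:recurrence}. Let an $\ell^2$-acyclic group act through the coupling on the limit tree of a lamination, without a fixed point. Then the action cannot be dissipative for the length measure, since otherwise points of the tree would give too many independent $\ell^2$-cocycles. This is related to the use of the first $\ell^2$-Betti number by Alvarez--Gaboriau \cite{AG} to rule out measured free splittings. We then turn recurrence into containment of a whole block group (Proposition~\ref{prop:contain}), using Adams' method of boundary measures \cite{Ada} and a martingale form of Hopf's argument. An induction on height finishes the proof. Recognizing subgroups from their orbit relations is the strategy of Kida \cite{Kid}.

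\begin{guide}
The facts that need relative train tracks are stated in \S\ref{sec:blocks} and proved in Appendix~\ref{app}. On a first reading of \S\ref{sec:recurrence}, one may take $K=G$, $B=L$ and $\partial Y=\emptyset$.
\end{guide}

\subsubsection*{Further directions}
Mutanguha conjectured that depth is a quasi-isometry invariant \cite[Conjecture 5.5]{Mut24}. We do not prove this. A quasi-isometry gives a topological coupling, and our theorem applies whenever that coupling has a nonzero invariant Radon measure. Without one, the dimension count in Proposition~\ref{prop:recurrence} is unavailable. Thus a counterexample would have to be a pair of quasi-isometric groups that are not measure equivalent. We also leave open the upward form of part (3) of the theorem.

\begin{ques}
Does $\beta_\omega$ send blocks of maximal laminations to blocks of maximal laminations?
\end{ques}

\section{Preliminaries}

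Throughout, $G=F\rtimes_\phi\ZZ$ and $G'=F'\rtimes_\psi\ZZ$ with $F,F'$ nonabelian. Primes denote objects attached to $G'$, and every statement holds with $G$ and $G'$ exchanged. Let $h\colon G\to\ZZ$ be the projection. The group $G$ is torsion-free, and its amenable subgroups are virtually abelian of rank at most two. Its action on $\partial F$ is Borel amenable, because that of $F$ is and $G/F$ is amenable.

\subsection{Nonattracting subgroups}

By a \emph{lamination} we mean an element of $\cL^+_\phi$, viewed as a closed $G$-invariant subset of $\partial^2F$. We write $\hgt(\Lambda)$ for its height and $\Lambda^\perp$ for the set of laminations not contained in $\Lambda$. A conjugation-invariant family of subgroups is \emph{malnormal} if its members are self-normalizing and distinct members intersect trivially.

For an upper set $U\subseteq\cL^+_\phi$, let $\cN(U)$ be the family of subgroups of $F$ in the nonattracting subgroup system of $U$, and let $\cM(U)$ be the family of their normalizers in $G$. We use the following from \cite[Theorem 3.1, Corollary 3.3, Lemmas 2.11, 2.12 and 3.4]{DGGMU}, which builds on \cite{HM,Mut22}.
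\begin{itemize}
\item[(N1)] $\cN(U)$ is malnormal in $F$ and consists of finitely many conjugacy classes of finitely generated groups. A nontrivial subgroup of $F$ lies in a member if and only if none of its elements is weakly attracted to a lamination in $U$.
\item[(N2)] $\cM(U)$ is a malnormal family of free-by-cyclic subgroups of $G$, whose intersections with $F$ are the members of $\cN(U)$. A noncyclic intersection of members of $\cM(U_1)$ and $\cM(U_2)$ is a member of $\cM(U_1\cup U_2)$.
\item[(N3)] $\cN(U)$ carries $\Lambda$ if and only if $\Lambda\notin U$.
\end{itemize}
For $K\in\cM(U)$, we identify the lamination poset of $K$ with the set of laminations having a generic leaf carried by $K\cap F$. This is a lower set of $\cL^+_\phi$. Put
\[\cM_k=\cM(\{\Lambda:\hgt(\Lambda)>k\}).\]
Thus $\cM_0$ consists of the maximal polynomially growing sub-mapping tori.

\subsection{Relative hyperbolicity}

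The group $G$ is hyperbolic relative to $\cM_0$ \cite{DL,Gho}. Free-by-cyclic subgroups are undistorted \cite{Mut24}, hence relatively quasiconvex \cite{Hru}. Relative hyperbolicity persists when the peripheral structure is enlarged to a malnormal family made of finitely many conjugacy classes of relatively quasiconvex subgroups \cite{Yan}. So $G$ is hyperbolic relative to every $\cM(U)$.

Suppose $\cM(U)\ne\{G\}$. Then $G$ acts as a convergence group on the Bowditch boundary, whose points are either conical or parabolic. We identify the parabolic points with the members of $\cM(U)$. The orbit relation on the boundary is hyperfinite \cite{Kar}, and conical points have cyclic stabilizers, so the action on conical points is Borel amenable. We write $\partial H$ for the limit set of a subgroup $H$.

\begin{lem}\label{lem:width}
Let $H$ be finitely generated and relatively quasiconvex, with $|\partial H|\ge2$. A conical point $\xi$ lies in $g\,\partial H$ for only finitely many cosets $gH$.
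\end{lem}
\begin{proof}
Choose $g_n\in G$ and $a\ne b$ with $g_n\xi\to a$ and $g_n\eta\to b$ for all $\eta\neq\xi$. Fix disjoint closed neighborhoods of $a$ and $b$. By dynamical quasiconvexity \cite{GP}, only a finite number $N$ of cosets have limit set meeting both. Given finitely many cosets $gH$ with $\xi\in g\,\partial H$, the cosets $g_ngH$ all have this property for large $n$. So there are at most $N$ of them.
\end{proof}

\subsection{Couplings}

A \emph{coupling} is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$ with a measure preserving action of $G\times G'$, in which each factor acts freely with a fundamental domain of finite measure. We fix one, and ignore null sets.

Let $B\le G'$ and let $S$ be a Borel $G$-space. A \emph{$B$-section} with values in $S$ is a $G$-equivariant, $B$-invariant measurable map $\sigma\colon\Omega_0\to S$, where $\Omega_0\subseteq\Omega$ is $(G\times B)$-invariant of positive measure. For $A\le G$, we write
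\[B\prec_\omega A\]
if $\sigma(\omega)=A$ for some $B$-section with values in $G/A$. The set of such $\omega$ is understood as an essential union. We write $B\prec_\omega\cM$ if this holds for some $A\in\cM$. This is a variant of Sako's embedding relation \cite{Sak}. It persists when $B$ shrinks or $A$ grows. Moreover, $B\prec_\omega A_1$ and $B\prec_\omega A_2$ imply $B\prec_\omega A_1\cap A_2$. The next lemma is standard.

\begin{lem}\label{lem:sections}
\begin{enumerate}
\item Suppose there is a $B$-section with values in $\Prob(S)$. If $G$ acts freely on $S$ with a Borel fundamental domain, then $B$ is finite. If $G$ acts Borel amenably, then $B$ is amenable.
\item Let $B$ be infinite and $\cM$ malnormal. Every $B$-section with values in $\Prob(\cM)$ takes Dirac values. In particular, two $B$-sections with values in $\cM$ agree where both are defined.
\item Let $B_1\le G'$. If $B\prec_\omega A$ and $A\prec_\omega B_1$ on a set of positive measure, then $B\cap B_1$ has finite index in $B$.
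\end{enumerate}
\end{lem}
\begin{proof}
(1) In the first case we get a section with values in $\Prob(G)$. Taking the atoms of largest mass gives one with values in the subsets of $G$ of some fixed finite size. Then $\{\omega:1\in\sigma(\omega)\}$ is $B$-invariant of finite positive measure, so $B$ is finite. In the second case, $G$ acts amenably on the quotient of $(\Omega_0\times S,\,m\otimes\sigma)$ by $B$. Hence $B$ acts amenably on the quotient by $G$, where it preserves a finite measure.

(2) A non-Dirac value gives a probability measure on ordered pairs of distinct members, and these form a free $G$-set.

(3) Let $\Xi,\Xi_1$ be the preimages of $A$ and $B_1$ under two sections, chosen so that $m(\Xi\cap\Xi_1)>0$. The sets $b(\Xi\cap\Xi_1)=\Xi\cap b\,\Xi_1$, for $b\in B/(B\cap B_1)$, are disjoint, $A$-invariant, and have the same positive $A$-covolume. But $\Xi$ has finite $A$-covolume.
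\end{proof}

When $B$ acts freely on $G\backslash\Omega_0$, the same proofs apply to sections that are invariant only under a subrelation of its orbit relation. In (1) and (2), one then reads ``has finite classes'' for finite, and ``has infinite classes'' for infinite.

\subsection{Acyclic pairs}

For a graph $Y$ of bounded degree, let $Z(Y)\subseteq\ell^2(EY)$ be the space of square-summable $1$-cycles.

\begin{defi}
An \emph{acyclic pair} for a group $L$ is a connected graph $Y$ with a free cocompact $L$-action, together with an invariant subgraph $\partial Y$, such that $Z(Y)$ is the closed span of $Z(\partial Y)$ and the finitely supported cycles. The stabilizers of the components of $\partial Y$ are the \emph{boundary groups}.
\end{defi}

Adding an orbit of edges to $Y$ preserves this property. If $L$ is free-by-cyclic and $Y$ is a Cayley graph, then $(Y,\emptyset)$ is acyclic, since $b_1^{(2)}(L)=0$ \cite{Luc}.

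Let $L\le G'$. A measurable field of closed subspaces $W_\omega\subseteq\ell^2(EY)$ that is $G$-invariant and $L$-equivariant has von Neumann dimension
\[\dim W=\int_{G\backslash\Omega}\ \sum_{e\in L\backslash EY}\langle P_{W_\omega}e,e\rangle\,dm,\]
where $P_{W_\omega}$ is the orthogonal projection. This is finite, positive unless $W=0$, and satisfies rank--nullity for bounded equivariant fields of operators \cite{Gab}.

\section{Blocks associated to attracting laminations}\label{sec:blocks}

\begin{defi}
Two generic leaves $\ell_1,\ell_2\in\partial^2F$ of $\Lambda$ are \emph{proximal} if there are $g_n\in G$ such that $g_n\ell_1$ and $g_n\ell_2$ converge to the same generic leaf of $\Lambda$. A \emph{block} of $\Lambda$ is a class $C$ of the equivalence relation generated by proximality. We write $H(C)$ for its stabilizer in $G$, and set $\hgt(C)=\hgt(\Lambda)$.
\end{defi}

The four results of this section are proved in Appendix~\ref{app}.

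\begin{prop}\label{prop:blocks}
The group $G$ acts transitively on the blocks of $\Lambda$. Let $C$ be one of them and $k=\hgt(C)$.
\begin{enumerate}
\item $H(C)$ is finitely generated and nonamenable. If $\Lambda\notin U$, it lies in a member of $\cM(U)$. If $\Lambda\in U$, none of its finite index subgroups does.
\item If $C_1\ne C$ is a block of $\Lambda$, then $H(C)\cap H(C_1)$ is cyclic or lies in a member of $\cM_{k-1}$.
\item $H(C)$ is relatively quasiconvex in $(G,\cM_{k-1})$.
\item $H(C)$ has an acyclic pair whose boundary groups are nonamenable and lie in members of $\cM_{k-1}$. For each $\Lambda_1<\Lambda$ there is a boundary group $E$ such that, whenever $\Lambda_1\in U$, no finite index subgroup of $E$ lies in a member of $\cM(U)$.
\end{enumerate}
\end{prop}

Applying (1) with $U=\Lambda^\perp$, and then (2), gives the following for any two blocks:
\begin{equation}\label{eq:rigid}
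\hgt(C_1)\ge\hgt(C)\ \text{ and }\ [H(C_1):H(C_1)\cap H(C)]<\infty\quad\Longrightarrow\quad C_1=C.
\end{equation}

We say that $\Lambda$ is \emph{on top} of $K\in\cM(U)$ if it comes from the highest exponentially growing stratum of some relative train track for the monodromy of $K$. In this case $U\cup\{\Lambda\}$ is an upper set.

\begin{lem}\label{lem:top}
Each $\Lambda$ is on top of a member of $\cM(\Lambda^\perp)$. If $K\in\cM(U)$ has a lamination of height at least $k$, then one of height at least $k$ is on top of $K$.
\end{lem}

For a complete $\RR$-tree $T$, let $\widehat T$ be the union of $T$ and its ends. It is compact in the observers' topology, which is generated by the directions at points of $T$.

\begin{prop}\label{prop:tree}
Let $\Lambda$ be on top of $K\in\cM(U)$. There are $\lambda>1$ and a complete $\RR$-tree $T$ with a $K$-action such that each $g\in G$ scales lengths by $\lambda^{-h(g)}$ on the disjoint union $\TT=G\times_KT$ of copies of $T$. Give $\TT$ its length measure, and call a point a \emph{vertex} if it has nontrivial stabilizer in $F$. Then:
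\begin{enumerate}
\item No nontrivial element fixes two points of a copy of $T$. Taking stabilizers identifies the vertices with the members of $\cM(U\cup\{\Lambda\})$ that lie in conjugates of $K$.
\item There is a directed graph $\cE$ with a free $G$-action and finite strongly connected quotient, and an equivariant assignment of a nondegenerate arc $\pi(e)\subset\TT$ to each node $e$. The arc $\pi(e)$ is subdivided by the arcs $\pi(e')$ with $e\to e'$, and lengths tend to zero along directed rays. Almost every $w\in\TT$ lies in all the arcs of a directed ray, and any two such rays have a common tail.
\item The components of $\cE$ correspond equivariantly to the blocks $C$ of $\Lambda$. The union of the arcs of a component is a subtree $T_C$.
\item Each point of $G\times_K\widehat T$ that is not a vertex determines, measurably and equivariantly, a nonempty finite subset of $\partial F$.
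\end{enumerate}
\end{prop}

\begin{prop}\label{prop:generate}
Let $K\in\cM(U)$ be nonamenable and let $\cQ$ be a malnormal family in $K$. Suppose that every block group in $K$, and every nonamenable subgroup of $K$ commensurating an infinite cyclic subgroup, lies in a member of $\cQ$. Then $K\in\cQ$.
\end{prop}

\section{Recurrence on limit trees}\label{sec:recurrence}

Fix $\Lambda$ on top of $K$, and let $\TT$ be as in Proposition~\ref{prop:tree}. For $L\le G'$, the action of $G\times L$ on $\Omega\times\TT$ is nonsingular and essentially free, with $L$ acting trivially on $\TT$. It splits into a \emph{dissipative} part, which has a fundamental domain, and a \emph{conservative} part, on which Poincar\'e recurrence holds.

\subsection{Acyclicity forces recurrence}

\begin{prop}\label{prop:recurrence}
Let $L\le G'$ have an acyclic pair $(Y,\partial Y)$, and let $B\le L$ be nonamenable. Let $\sigma$ be a $B$-section on $\Omega_0$ whose values are either copies of $T$ or subtrees $T_C$. Assume that:
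\begin{enumerate}
\item[(a)] no $B$-section defined on a subset of $\Omega_0$ takes values in the vertices of $\TT$; and
\item[(b)] either $\partial Y=\emptyset$, or $B=L$ and every boundary group is infinite and has a section on $\Omega_0$ whose value at $\omega$ is a vertex of $\sigma(\omega)$.
\end{enumerate}
Then $\{(\omega,w):\omega\in\Omega_0,\ w\in\sigma(\omega)\}$ meets the conservative part for $G\times L$ in positive measure.
\end{prop}

\begin{proof}
Suppose instead that this set is dissipative.

\medskip\noindent\emph{Step 0: reductions.}
By Hall's theorem, $A=K\cap F$ is a free factor of a finite index subgroup $F_0\le F$. Choose $s\in K$ with $h(s)>0$ that normalizes $F_0$. Replace $G$ by $F_0\rtimes\langle s\rangle$ and $K$ by $A\rtimes\langle s\rangle$. Keep only the copies of $T$ in the orbit of $T$, restrict $\Omega_0$ accordingly, and rescale $h$ and $\lambda$ so that $h(s)=1$.

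Next, multiply $\Omega$ by a free probability measure preserving action of $G\times G'$, and by the $2$-adic odometer on which $G$ acts through $h$. Now $G'$ acts freely on $G\backslash\Omega$. Also, each $\omega$ determines, equivariantly, partitions $\mathcal I_j$ of $\ZZ$ into intervals of length $2^j$, such that any two integers lie in one interval for all large $j$.

These changes preserve dissipativity and (b). They preserve (a) by averaging and Lemma~\ref{lem:sections}(2). If $\partial Y\neq\emptyset$, we also replace $\Omega$ by $\Omega_0$; only the action of $G\times L$ will be used.

Since $A$ is a free factor, we can join the copies of $T$ by an $F$-invariant family of edges to form a tree $\TT_0$, as in the Bass--Serre tree of a free splitting. Put $\TT_n=s^n\TT_0$. Let $\len_n(x,x')$ be $\lambda^n$ times the length of the part of the segment $[x,x']\subset\TT_n$ that lies in $\TT$. Then $\len_{n+h(g)}(gx,gx')=\len_n(x,x')$.

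Choose measurable maps $q_\omega\colon VY\to\TT$ and $h_\omega\colon VY\to\ZZ$, the \emph{position} and the \emph{level}, with
\[q_{(g,l)\omega}(ly)=g\,q_\omega(y),\qquad h_{(g,l)\omega}(ly)=h(g)+h_\omega(y).\]
This is possible because $G\times L$ has a fundamental domain in $\Omega\times VY$. Fix $y_0\in VY$. We arrange that $q_\omega(ly_0)\in\sigma(l^{-1}\omega)$ whenever $l^{-1}\omega\in\Omega_0$. Using (b), we also arrange that $q_\omega$ is constant on each component of $\partial Y$. We usually omit $\omega$.

\medskip\noindent\emph{Step 1: a nonamenable graph within the levels.}
For $l^{-1}\omega\in\Omega_0$, partition the set $lBy_0$ by level. The parts are the classes of a subrelation $\mathcal A$ of the orbit relation of $B$ on $G\backslash\Omega_0$. Being the kernel of a cocycle to $\ZZ$, the relation $\mathcal A$ is nowhere amenable.

Enumerate $B$. Consider the graph that joins $ly_0$ to $lby_0$ when they are $\mathcal A$-equivalent, at level $n$ say, $b$ is among the first $j$ elements, and their positions are at $\len_n$-distance at most $j$. These graphs have bounded degree and exhaust $\mathcal A$, so one of them is not hyperfinite. By \cite{Kai}, it induces a graph with positive Cheeger constant on some set $V$ of positive measure. We regard $V$ as an equivariant random subset of $VY$. For all larger $j$, the graph $\Delta_j$ induced on $V$ has positive Cheeger constant too. The positions of each of its components lie in a single value of $\sigma$.

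We claim that, for some $j$, there is a positive measure set of pairs $(\omega,w)$ such that
\begin{equation}\label{eq:essential}
\text{some component of $\Delta_j$ has infinitely many vertices positioned on each side of $w$.}
\end{equation}
If not, the positions of each component have only one accumulation point in the corresponding copy of $\widehat T$, since two would bound an arc of points satisfying \eqref{eq:essential}. This point does not depend on $j$. So each $\mathcal A$-class meeting $V$ determines a point $c$ equivariantly. As $\mathcal A$ is nowhere amenable, Proposition~\ref{prop:tree}(4) and Lemma~\ref{lem:sections}(1) show that $c$ is a vertex.

For fixed $n$, a second equivariant choice of vertex for a class is the point $c$ of the class $n$ levels higher in the same set $lBy_0$, when that is defined. The two choices agree by Lemma~\ref{lem:sections}(2). Hence $c$ depends only on $lBy_0$. This defines a $B$-section, contrary to (a), and proves the claim.

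Fix such a graph $\Delta=\Delta_j$. After adding finitely many orbits of edges to $Y$, we may regard $\Delta$ as a subgraph of $Y$. Pairs satisfying \eqref{eq:essential} are dissipative, because the values of $\sigma$ are convex.

\medskip\noindent\emph{Step 2: finite cuts.}
For a finite interval $I\subset\ZZ$ and $M\in\mathbb N$, let $Y(I,M)$ consist of the edges whose endpoints have levels in $I$ and positions at $\len_{\max I}$-distance at most $M$. Let $\nu_{I,M}(\omega,w)$ be the number of these edges whose segment in $\TT_{\max I}$ contains $w$. For fixed $N$ and $M$, the measure $\sum_{|I|=N}\lambda^{\max I}\nu_{I,M}\,dm\,dw$ is $(G\times L)$-invariant. If $D$ is a fundamental domain for the dissipative part, we can therefore sum over edges first and obtain
\[\int_D\sum_{|I|=N}\lambda^{\max I}\,\nu_{I,M}\,dm\,dw\ \le\ NM\,|L\backslash EY|\,m(G\backslash\Omega)<\infty.\]
So almost every dissipative pair $(\omega,w)$ is \emph{tame}, in the following sense. All $\nu_{I,M}$ are finite; for fixed $|I|$ and $M$ they vanish when $\max I$ is large; and $w$ has valence two in every $\TT_n$ and is not a position.

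For such a pair, choose a side of $w$ in its copy of $T$. Let $u_{w,I}\colon VY\to\{0,1\}$ record whether the position of a vertex lies on the corresponding side of $w$ in $\TT_{\max I}$. The restriction of the coboundary $du_{w,I}$ to $\Delta$ does not depend on $I$. Let $c_{w,n}$ be the part of this restriction at level $n$. It has finite support, and it is zero for large $n$.

Let $P$ be the orthogonal projection onto $Z(\Delta)$; it preserves levels. If \eqref{eq:essential} holds for a component at level $n$, then $Pc_{w,n}\ne0$. Indeed, the Cheeger bound makes the range of $d$ on $\ell^2(V)$ closed. So $Pc_{w,n}=0$ would make $u_{w,I}$ the sum of a constant and an $\ell^2$-function on that component, and one side would be finite.

Now consider the largest $n$ with $Pc_{w,n}\ne0$. By measurable selection, there are an equivariant random set $V_0\subseteq V$ of positive measure and an equivariant choice of tame points $w(y)$, $y\in V_0$, such that
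\begin{equation}\label{eq:triangular}
Pc_{w(y),h_\omega(y)}\neq0,\qquad Pc_{w(y),n}=0\quad\text{for }n>h_\omega(y).
\end{equation}
Let $W$ be the closed span of the vectors $Pc_{w(y),h_\omega(y)}$. Then $\dim W>0$.

\medskip\noindent\emph{Step 3: counting dimensions.}
Put $Y_j=\bigcup_{I\in\mathcal I_j}Y(I,M_j)$. By Borel--Cantelli, we can choose $M_j$ so large that $\Delta\subseteq Y_j$ and every edge of $Y$ lies in $Y_j$ for all large $j$. Let $R_j$ be the closed span of $Z(\partial Y)$ and the finite cycles of $Y_j$. By acyclicity, the projections onto $R_j$ converge strongly to the projection onto $Z(Y)$. Hence $\dim R_j\to\dim Z(Y)$.

Fix $j$. For $y\in V_0$, let $I\in\mathcal I_j$ contain the level of $y$. Let $c_y$ equal $du_{w(y),I}$ on $Y(I,M_j)$ and zero elsewhere. This cochain has finite support, vanishes on $\partial Y$, and is orthogonal to every finite cycle of $Y_j$. Thus $c_y\perp R_j$. Since $Z(\Delta)\subseteq Z(Y)$, the closed span $W_j$ of the vectors $Pc_y$ satisfies
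\[\dim W_j\le\dim Z(Y)-\dim R_j.\]

On the other hand, $Pc_y=\sum_{n\in I}Pc_{w(y),n}$. Let $W_j^{i}$ be the closed span of those $Pc_y$ for which the level of $y$ is among the lowest $i$ levels of its interval. By \eqref{eq:triangular}, restriction to the $i$-th level of every interval kills $W_j^{i-1}$, and maps $W_j^i$ densely onto the part of $W$ at those levels. Applying rank--nullity and summing over $i\le2^j$ gives $\dim W_j\ge\dim W$. For large $j$, the two bounds contradict each other.
\end{proof}

\subsection{Recurrence forces containment}

\begin{lem}\label{lem:hopf}
Let $S$ be a countable $G'$-set. Every $G$-invariant, $G'$-equivariant measurable map $\tau\colon\Omega\times\TT\to S$ is essentially constant on $\{\omega\}\times T_C$, for almost every $\omega$ and every block $C$ of $\Lambda$.
\end{lem}
\begin{proof}
For a node $e$ of $\cE$, let $\epsilon(\omega,e)$ be the proportion of $\pi(e)$ on which $\tau(\omega,\cdot)$ differs from its most frequent value. Let $\Pi$ be the Markov operator on $\cE$ with transition probabilities $|\pi(e')|/|\pi(e)|$ for $e\to e'$. Then $\epsilon\ge\Pi\epsilon$, and $\Pi^n\epsilon\to0$ by martingale convergence. The integral of $\epsilon$ over $G'\backslash\Omega$ has the same two properties, and it is a function on the finite set $G\backslash\cE$. A superharmonic function for a finite irreducible chain is constant. So this integral vanishes, and $\tau(\omega,\cdot)$ is constant on each $\pi(e)$. The constants agree when $e\to e'$.
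\end{proof}

The value of $\tau$ on $\{\omega\}\times T_C$ is therefore an $H(C)$-section.

\begin{prop}\label{prop:contain}
Let $L\le G'$ and let $C$ be a block of $\Lambda$. The following hold for almost every $(\omega,w)\in\Omega\times T_C$ in the conservative part for $G\times L$.
\begin{enumerate}
\item If $L\in\cM'(U')$, then $H(C)\prec_\omega L$.
\item If $L=H(C')$ with $\hgt(C')=k$, then $H(C)\prec_\omega L$ or $H(C)\prec_\omega\cM'_{k-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $L\neq G'$ in (1). Let $\partial$ be the Bowditch boundary of $G'$ relative to $\cM'(U')$ in case (1), and relative to $\cM'_{k-1}$ in case (2).

The group $G\times G'$ has a fundamental domain in $\Omega\times\cE$, so there is a $G$-invariant, $G'$-equivariant map $\Omega\times\cE\to\Prob(\partial)$. Average it over longer and longer initial segments of a ray given by Proposition~\ref{prop:tree}(2), and take a weak$^*$ limit. As the ray is unique up to tails, we obtain a $G$-invariant, $G'$-equivariant map
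\[\mu\colon\Omega\times\TT\to\Prob(\partial).\]

Apply recurrence to preimages of small open subsets of $\Prob(\partial)$, intersected with fundamental domains for $G$. For almost every conservative point $x$, this gives distinct $l_n\in L$ with $l_n\mu(x)\to\mu(x)$. By the convergence property, $\mu(x)$ is then supported on at most two points of $\partial L$. In case (1), $\mu(x)$ is the Dirac mass at $L$. We conclude by applying Lemma~\ref{lem:hopf} to the map that equals the parabolic point carrying $\mu$ when there is one, and a fixed symbol otherwise.

In case (2), suppose first that $\mu(x)$ is supported on a finite set of parabolic points. Lemmas~\ref{lem:hopf} and~\ref{lem:sections}(2) give $H(C)\prec_\omega\cM'_{k-1}$. Otherwise the support contains a conical point. Let $\tau(x)$ be the set of blocks $C_1'\in G'C'$ such that $\partial H(C_1')$ contains the support of $\mu(x)$. It contains $C'$, and it is finite by Lemma~\ref{lem:width} and Proposition~\ref{prop:blocks}(3). Define $\tau$ by the same rule wherever the support contains a conical point, and let it be empty elsewhere. By Lemma~\ref{lem:hopf}, it yields an $H(C)$-section with values in finite sets of blocks.

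Where the value is $\{C'\}$, we have $H(C)\prec_\omega L$. Where it has two or more elements, consider its ordered pairs of distinct blocks. Their stabilizers are nonamenable by Lemma~\ref{lem:sections}(1), so each lies in a unique member of $\cM'_{k-1}$ by Proposition~\ref{prop:blocks}(2). Lemma~\ref{lem:sections}(2) now gives $H(C)\prec_\omega\cM'_{k-1}$.
\end{proof}

\section{Measure equivalence invariance of lamination depth}

\subsection{From blocks to mapping tori}

\begin{lem}\label{lem:generate}
Let $K\in\cM(U)$ be nonamenable. If $H(C)\prec_\omega\cM'(U')$ almost everywhere for every block group $H(C)\le K$, then $K\prec_\omega\cM'(U')$ almost everywhere.
\end{lem}
\begin{proof}
We may assume $\cM'(U')\ne\{G'\}$. The group $K$ acts by precomposition on the $G'$-equivariant maps $\Omega\to\cM'(U')$. By Lemma~\ref{lem:sections}(2), the nontrivial stabilizers form a malnormal family $\cQ$, and each block group in $K$ lies in a member. By Proposition~\ref{prop:generate}, it remains to treat a nonamenable $B\le K$ that commensurates an infinite cyclic group $\langle c\rangle$.

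We follow Adams \cite{Ada}. Let $\partial$ be the Bowditch boundary of $(G',\cM'(U'))$. By amenability there are $\langle c\rangle$-sections $\Omega\to\Prob(\partial)$. The action on distinct triples is free and proper, so their values are supported on at most two points by Lemma~\ref{lem:sections}(1). Taking countable convex combinations, we find a section whose support contains the supports of all others. By averaging, this largest support is the same for every finite index subgroup of $\langle c\rangle$. It is therefore a $B$-section. As $B$ is nonamenable, the support contains no conical point. By Lemma~\ref{lem:sections}(2), it is a single parabolic point.
\end{proof}

\subsection{Blocks are matched}

\begin{theo}\label{thm:main}
For almost every $\omega\in\Omega$, the condition
\[H(C)\prec_\omega H(C')\quad\text{and}\quad H(C')\prec_\omega H(C)\]
defines a bijection $\beta_\omega\colon\cC(\phi)\to\cC(\psi)$, $C\mapsto C'$. It satisfies $\beta_{(g,g')\omega}(gC)=g'\beta_\omega(C)$, and:
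\begin{enumerate}
\item $H(C)$ is measure equivalent to $H(\beta_\omega C)$;
\item $\beta_\omega$ preserves height; and
\item if $\beta_\omega$ matches a block of $\Lambda$ with a block of $\Lambda'$, then for each $\Lambda_1<\Lambda$ it matches a block of $\Lambda_1$ with a block of some $\Lambda_1'<\Lambda'$, and symmetrically.
\end{enumerate}
\end{theo}

\begin{proof}
By Lemma~\ref{lem:sections}(3) and \eqref{eq:rigid}, each block is matched with at most one block. Equivariance is immediate. For (1), intersect the preimages of $C$ and $C'$ under two sections witnessing the match; this is a coupling of $H(C)$ and $H(C')$.

We show by induction on $k\ge0$ that every block of height at most $k$ is matched with one of the same height, and that
\begin{equation}\tag{$P_k$}
K\prec_\omega\cM'_k\ \text{ almost everywhere, for every nonamenable }K\in\cM_k.
\end{equation}
Both statements are proved along with their mirror images. Members of $\cM_0$ contain no block groups, so Lemma~\ref{lem:generate} gives $(P_0)$.

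Let $k\ge1$. The mirror of $(P_{k-1})$ and Lemma~\ref{lem:sections}(1),(3) give the following statement, whose mirror also holds.
\begin{itemize}
\item[($*$)] If $B\le G$ is nonamenable and $B\prec_\omega\cM'_{k-1}$ on a set of positive measure, then a finite index subgroup of $B$ lies in a member of $\cM_{k-1}$.
\end{itemize}
In particular, no block group of height at least $k$, on either side, satisfies the hypothesis of $(*)$ or of its mirror. Fix a block $C$ of height $k$, belonging to $\Lambda$.

\medskip\noindent\emph{Step 1: for almost every $\omega$, there is $C'$ with $\hgt(C')\ge k$ and $H(C')\prec_\omega H(C)$.}
Suppose this fails on a set $\Omega_1$ of positive measure, which is $(H(C)\times G')$-invariant. Consider upper sets $U'$ of laminations of height at least $k$ such that $H(C)\prec_\omega\cM'(U')$ on a positive measure subset of $\Omega_1$. The empty set is one. Choose $U'$ maximal, and choose an $H(C)$-section $\sigma$ on some $\Omega_0\subseteq\Omega_1$ with values in the conjugates of some $K'\in\cM'(U')$.

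By $(*)$, $K'$ does not lie in a member of $\cM'_{k-1}$, so it has a lamination of height at least $k$. By Lemma~\ref{lem:top}, some such $\Lambda'$ is on top of $K'$. Let $\TT'$ be the associated forest, and regard the values of $\sigma$ as its components.

We apply the mirror of Proposition~\ref{prop:recurrence} with $B=L=H(C)$ and the acyclic pair of Proposition~\ref{prop:blocks}(4). Hypothesis (a) is the maximality of $U'$. For (b), each boundary group satisfies $E\prec_\omega\cM'_{k-1}$ by $(P_{k-1})$, and hence $E\prec_\omega\cM'(U'\cup\{\Lambda'\})$. The member involved lies in a member of $\cM'(U')$, which is $\sigma(\omega)$ by Lemma~\ref{lem:sections}(2). So it is a vertex of $\sigma(\omega)$, as required.

We obtain a block $C'$ of $\Lambda'$ such that $\Omega_0\times T_{C'}$ meets the conservative part in positive measure. Now apply Proposition~\ref{prop:contain}(2). Its second alternative is excluded by $(*)$. So $H(C')\prec_\omega H(C)$ on a positive measure subset of $\Omega_1$, a contradiction.

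\medskip\noindent\emph{Step 2: this $C'$ has height $k$.}
Suppose that $H(C')\prec_\omega H(C)$ on a set of positive measure and $j=\hgt(C')>k$. Apply Proposition~\ref{prop:blocks}(4) to $C'$ and a lamination of height $j-1$ below it. We get a nonamenable $E'\le H(C')$ that lies in some $N'\in\cM'_{j-1}$, and has no finite index subgroup in a member of $\cM'_{k-1}$.

Let $\TT$ be the forest for $\Lambda$ on top of a member of $\cM(\Lambda^\perp)$. Its vertex stabilizers lie in members of $\cM_{k-1}$. By $(*)$, no $E'$-section takes values in its vertices. A section witnessing $H(C')\prec_\omega H(C)$ is an $E'$-section with values in the translates of $T_C$. So Proposition~\ref{prop:recurrence} applies with $B=E'$, $L=N'$ and $\partial Y=\emptyset$.

By Proposition~\ref{prop:contain}(1), there is a set of positive measure on which both $H(C')\prec_\omega H(C)$ and $H(C)\prec_\omega N'$. By Lemma~\ref{lem:sections}(3), a finite index subgroup of $H(C')$ lies in $N'$. This contradicts Proposition~\ref{prop:blocks}(1).

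\medskip\noindent\emph{Step 3: closing the induction.}
Apply the mirror of Steps 1 and 2 to $C'$. For almost every $\omega$ we get blocks $C'$ and $C_1$ of height $k$ with
\[H(C_1)\prec_\omega H(C')\prec_\omega H(C).\]
By Lemma~\ref{lem:sections}(3) and \eqref{eq:rigid}, $C_1=C$. So $C$ is matched with $C'$. Every block group in a member of $\cM_k$ now satisfies $H(C)\prec_\omega\cM'_k$, and Lemma~\ref{lem:generate} gives $(P_k)$. This proves that $\beta_\omega$ is a height-preserving bijection.

\medskip\noindent\emph{Step 4: the order.}
We prove (3) by induction on $k=\hgt(\Lambda)$. For given $\Lambda_1<\Lambda$ and $\Lambda'$, the set where (3) fails is $(G\times G')$-invariant. If it has positive measure, we may take it to be $\Omega$. Put
\[U=\{\Lambda_2:\Lambda_2\ge\Lambda_1\},\qquad U'=(\Lambda')^\perp\cup\{\Lambda'\}.\]
No block of a lamination $\Lambda_2'<\Lambda'$ is matched with a block of $\Lambda_1$. By the induction hypothesis, none is matched with a block of any lamination in $U$. By Proposition~\ref{prop:blocks}(1) and Lemma~\ref{lem:generate}, every nonamenable $K'\in\cM'(U')$ therefore satisfies $K'\prec_\omega\cM(U)$ almost everywhere.

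Let $C$ and $C'$ be blocks of $\Lambda$ and $\Lambda'$ that are matched on a set of positive measure. Let $E\le H(C)$ be the boundary group given by Proposition~\ref{prop:blocks}(4) for $\Lambda_1$. On that set, $E\prec_\omega\cM'((\Lambda')^\perp)$, and $E\prec_\omega\cM'_{k-1}$ by $(P_{k-1})$. By (N2) and Lemma~\ref{lem:sections}(1), $E\prec_\omega K'$ for a nonamenable $K'\in\cM'(U')$. Lemma~\ref{lem:sections}(3) puts a finite index subgroup of $E$ in a member of $\cM(U)$, contrary to the choice of $E$.
\end{proof}

\begin{coro}\label{cor:depth}
If $M(\phi)$ and $M(\psi)$ are measure equivalent, then $\delta(\phi)=\delta(\psi)$.
\end{coro}
\begin{proof}
If one fiber is cyclic, both groups are amenable and both depths are zero. Otherwise apply Theorem~\ref{thm:main}(2), since the depth is the largest height of a block.
\end{proof}

\begin{coro}[{\cite[Theorem 6.3]{DGGMU}}]
An isomorphism $G\to G'$ induces an order-isomorphism $\cL^+_\phi\to\cL^+_\psi$.
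\end{coro}
\begin{proof}
Take $\Omega=G$ with the left and right actions. Then $\beta_1$ intertwines the two actions on blocks, so it induces a bijection of orbit sets. By Theorem~\ref{thm:main}(3), this bijection and its inverse preserve the order.
\end{proof}

\section{Applications and examples}

We use two results of Handel--Mosher. Every leaf of a geometric attracting lamination is dense in it, and the nonattracting system of a nongeometric attracting lamination is a free factor system \cite[Propositions I.2.15 and III.1.4]{HM}. Consequently:
\begin{equation}\label{eq:ffs}
\text{if $\hgt(\Lambda)\ge2$, then the nonattracting system of $\Lambda$ is a free factor system.}
\end{equation}

\begin{example}\label{ex:depth}
Let $F^{d}$ be the free group on $a_i,b_i,c_i$ for $1\le i\le d$, put $a_0=1$, and define
\[\Phi_d\colon\quad a_i\mapsto b_ia_{i-1},\qquad b_i\mapsto c_i,\qquad c_i\mapsto a_ib_i.\]
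The automorphism $\Phi_1$ is a standard fully irreducible atoroidal example; see \cite{GS} and \cite[Theorem 4.1]{BH}. The map $\Phi_d$ is positive and has $d$ exponentially growing strata. The leaves of the $i$-th lamination contain every iterate of $a_{i-1}$. So the laminations form a chain, and the depth is $d$.

We claim that $\Phi_d$ is atoroidal. For $d\ge2$, the nonattracting system of the top lamination is a proper invariant free factor system $\mathcal F$ supporting $F^{d-1}$, by \eqref{eq:ffs}. Killing $F^{d-1}$ turns $\mathcal F$ into a $\Phi_1$-invariant free factor system, which is empty or the whole group. In the latter case, $\mathcal F$ would have a second component with monodromy $\Phi_1$. That component would carry a lamination not carried by $F^{d-1}$, hence the top one, which is impossible. So $\mathcal F=\{[F^{d-1}]\}$. Periodic conjugacy classes are not attracted, so the claim follows by induction.
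\end{example}

\begin{coro}\label{cor:hyp}
Hyperbolic free-by-cyclic groups fall into infinitely many measure equivalence classes. If two of them are measure equivalent and one has irreducible monodromy, then so does the other.
\end{coro}
\begin{proof}
By \cite{Bri}, the mapping torus is hyperbolic exactly when the monodromy is atoroidal. The first claim follows from Example~\ref{ex:depth} and Corollary~\ref{cor:depth}. For the second, it suffices by Theorem~\ref{thm:main} to show that an atoroidal $\phi$ is irreducible if and only if it has exactly one block.

A nonempty proper invariant free factor system carries a lamination, since $\phi$ is atoroidal. Proximal leaves are carried by the same conjugate of a factor, so there are infinitely many blocks. Conversely, let $\phi$ be irreducible and take a train track with one stratum. In the tree $S$ of \S\ref{app:complex}, the edge stabilizers in $F$ are trivial. So the nontrivial groups $H(C)\cap F$ form an invariant free factor system. By irreducibility, $F$ fixes the vertex of every block. Since it fixes no edge, there is only one block.
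\end{proof}

\begin{example}\label{ex:spectrum}
Let $F=\langle a,b,c,d,x,e,f\rangle$ and
\[\Phi\colon\ a\mapsto ab,\quad b\mapsto bab,\quad c\mapsto bcd,\quad d\mapsto dcd,\quad x\mapsto x,\quad e\mapsto c\,xax^{-1}\,ef,\quad f\mapsto fef.\]
No cancellation occurs under iteration. The attracting laminations form a chain $\Lambda_{ab}\subset\Lambda_{cd}\subset\Lambda_{ef}$, so the depth spectrum is $\{3\}$.

The subgroup of words with even exponent sum in $x$ is invariant. In the corresponding double cover of the rose, lift $\Phi$ so that it fixes both vertices. Each lamination has two lifts, indexed by the sheets $0$ and $1$. Leaves of $\Lambda_{ef}^0$ enter sheet $1$ only to run over the paths $\Phi^n(a)$. So $\Lambda^0_{ef}$ contains $\Lambda^1_{ab}$ but not $\Lambda^1_{cd}$, and $\Lambda^0_{cd}$ does not contain $\Lambda^1_{ab}$. Hence $\Lambda^1_{ab}\subset\Lambda^0_{ef}$ is a maximal chain, and the depth spectrum of the cover is $\{2,3\}$.

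Thus a maximal chain need not project to a maximal chain. This is the gap in the statement about spectra in \cite[Proposition 2.17]{DGGMU}, which we have not used.
\end{example}

\appendix
\section{Blocks and relative train tracks}\label{app}

\subsection{The mapping torus complex}\label{app:complex}

Let $K\in\cM(U)$ be nonamenable and $A=K\cap F$. Let $f\colon\Gamma\to\Gamma$ be a relative train track for the monodromy of $K$, with filtration $\emptyset=\Gamma_0\subset\Gamma_1\subset\cdots$ and strata $\Sigma_r$. The universal cover $X$ of the mapping torus of $f$ contains copies $X_n$ of the tree $\widetilde\Gamma$, called levels, with maps $f\colon X_n\to X_{n+1}$. It has a vertical edge from each vertex $v$ to $f(v)$, and a $2$-cell joining each horizontal edge $e$ to $f(e)$. We choose the sign of $h$ so that it increases with the level. All ends of all levels are identified with points of $\partial A$.

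Let $X^r$ consist of all vertices, all vertical edges, and the cells over $\Gamma_r$. The map $f$ permutes the noncontractible components of $\Gamma_r$ by homotopy equivalences. So each component $D$ of $X^r$ is simply connected, and its stabilizer $G_D$ is infinite cyclic or free-by-cyclic. A zero stratum does not change these stabilizers.

For an irreducible stratum $\Sigma_r$, let $\cE_r$ be the set of edges of $X$ over $\Sigma_r$, with $e\to e'$ when $e'\subseteq f(e)$. Its quotient by $K$ is finite and strongly connected, so $K$ acts transitively on its components. For a component $C$, let $X_C$ be the union of the closed $2$-cells of its edges, and put $\partial X_C=X_C\cap X^{r-1}$. The stabilizer $G_C$ acts freely and cocompactly on the connected complex $X_C$.

Each component of $\partial X_C$ contains an endpoint $v$ of some $e\in C$. The vertical edge at $v$, followed by the initial part of $f(e)$ below $\Sigma_r$, leads to such an endpoint at the next level. So the components of $\partial X_C$ are infinite, and their stabilizers are infinite and finitely generated.

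Fix a component $D^+$ of $X^r$. Form a bipartite graph $S$ whose vertices are the complexes $X_C$ and the components of $X^{r-1}$ inside $D^+$, and whose edges are the components of the $\partial X_C$. It is a tree because $D^+$ is simply connected, and $G_{D^+}$ acts on it.

Now let $\Sigma_r$ be exponentially growing, with lamination $\Lambda$. A \emph{tile} is the tightened path $f^n_\#(e)$ for some $e\in\cE_r$. We use the following from \cite[Lemma 5.8]{BH} and \cite[\S3.1]{BFH}. The $\Sigma_r$-edges of this tile are the $n$-step successors of $e$. Its maximal subpaths below $\Sigma_r$ are tightened iterates of the maximal such subpaths of the paths $f(e')$, $e'\in\cE_r$. Every tile lies in a generic leaf. At each level, a generic leaf carried by $A$ is an increasing union of tiles.

The convex hulls of distinct members of a family $\cN(U)$ have uniformly bounded overlap. Hence
\begin{equation}\label{eq:samecarrier}
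\text{proximal leaves carried by $\cN(U)$ are carried by the same member.}
\end{equation}
Two generic leaves carried by $A$ are proximal exactly when they share an edge of $\cE_r$ at some level. Indeed, they then share tiles of all orders at later levels; conversely, a long common segment of a generic leaf crosses $\Sigma_r$. By the exhaustion by tiles, all the $\Sigma_r$-edges of one leaf, at all levels, lie in one component of $\cE_r$. Therefore \emph{the blocks of $\Lambda$ carried by $A$ correspond to the components $C$ of $\cE_r$, and $H(C)=G_C$}.

\begin{proof}[Proof of Lemma~\ref{lem:top}]
If $\Lambda_1<\Lambda$, then the stratum of $\Lambda_1$ lies below that of $\Lambda$. This gives the first claim. If $K$ has depth one, any relative train track gives the second. Otherwise, take $\Lambda$ of largest height in $K$. By \eqref{eq:ffs} and (N3), its nonattracting system in $A$ is an invariant free factor system carrying all the other laminations of $K$. Choose a relative train track in which this system is realized by a filtration element \cite[Lemma 2.6.7]{BFH}.
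\end{proof}

\subsection{The limit tree}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
The construction is standard; compare \cite{Mut22}. Let $\Sigma_r$ be the highest exponentially growing stratum, with Perron--Frobenius eigenvalue $\rho$. The transition matrix of the higher strata has spectral radius at most one. So there are edge weights $\ell\ge0$, zero on $\Gamma_{r-1}$ and positive on $\Sigma_r$, with $\ell(f(e))=\rho\,\ell(e)$. For vertices $x,y$ of $X$, whose forward images at level $n$ are $x_n,y_n$, put
\[d(x,y)=\lim_n\rho^{-n}\ell[x_n,y_n].\]
The sequence is nonincreasing, and $d$ is a $0$-hyperbolic pseudometric. Let $T$ be the completion of the $\RR$-tree that it spans. The group $K$ acts by homotheties as stated.

For a horizontal edge $e$, let $\pi(e)$ be the arc between its endpoints. If $e\in\cE_r$ is at level $n$, then $\pi(e)$ has length $\rho^{-n}\ell(e)$ and is subdivided by the arcs of its successors. For any $e$, the arcs of the edges of $f^j(e)$ cover $\pi(e)$, and only polynomially many of these edges lie above $\Sigma_r$. So the arcs of $\cE_r$ cover $T$ up to a null set.

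Let $e,e'\in\cE_r$ be at the same level. In a tree, the overlap of two segments is a continuous function of the distances between their endpoints. So the normalized length of $f^j_\#(e)\cap f^j_\#(e')$ converges to that of $\pi(e)\cap\pi(e')$. Hence almost every point of this intersection lies in the arc of a common iterated successor. This proves (2) and (3), with $\cE=G\times_K\cE_r$.

An element of $A$ fixing an arc fixes the tail of a ray, so it is trivial. An element of $K\setminus A$ has ratio different from one, so it fixes at most one point.

If $g\in A$ is loxodromic, its axis meets some $\pi(e)$, $e\in\cE_r$, in a nondegenerate arc. By the overlap argument, its axes in the trees $X_n$ contain tiles of arbitrarily large order, so $g$ is weakly attracted to $\Lambda$. Conversely, if $g$ is attracted, its axis at some level contains a tile of large $\ell$-length. By bounded cancellation, a definite proportion of this tile survives all iterations, so $g$ is loxodromic. Now (N1) and (N2) give (1).

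Every edge of $\cE_r$ lies on an $r$-legal periodic line, obtained from two coherently oriented translates of it in a tile. So the minimal $A$-subtree is dense in $T$. It has trivial arc stabilizers and admits an expanding homothety, so it has dense orbits. For such trees, the orbit maps have a unique continuous extension $Q\colon\partial A\to\widehat T$. It is surjective and independent of the base point, hence $K$-equivariant. By the index theorem of Coulbois--Hilion \cite{CH}, $Q^{-1}(x)$ is finite when $x\in T$ has trivial stabilizer in $A$. Ends have exactly one preimage; see \cite{CH} again. This proves (4).
\end{proof}

\subsection{Block groups}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Choose $K\in\cM(\Lambda^\perp)$ carrying $C$. Let $\Sigma_r$ be the stratum of $\Lambda$ and $T$ its limit tree. The vertex stabilizers of $T$ lie in members of $\cM_{k-1}$. Transitivity and finite generation were shown in \S\ref{app:complex}.

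(1) The containment for $\Lambda\notin U$ follows from (N3) and \eqref{eq:samecarrier}. A long tile of $C$ contains two coherently oriented edges in one $H(C)$-orbit. They differ by an element $g\in H(C)\cap F$ that is loxodromic in $T$. All its powers are attracted to $\Lambda$, which settles the case $\Lambda\in U$. The group $H(C)$ also contains elements outside $F$, and these rescale translation lengths. So $H(C)\cap F$ is not cyclic, and $H(C)$ is nonamenable.

(2) If $C_1$ is carried by another conjugate of $K$, the intersection is trivial. Otherwise, $H(C)\cap H(C_1)\cap F$ preserves the subtrees $T_C$ and $T_{C_1}$. They meet in a null set, so this group contains no loxodromic element. It is thus trivial or fixes a unique vertex, which $H(C)\cap H(C_1)$ then also fixes. In the same way, the stabilizer of each component of $X^{r-1}$ is cyclic or lies in a member of $\cM_{k-1}$.

(3) Let $D^+$ be the component of $X^r$ containing $X_C$. The free-by-cyclic group $G_{D^+}$ is relatively quasiconvex, and is relatively hyperbolic for the induced peripheral structure \cite{Hru}. The edge stabilizers of $S$ are finitely generated, and are cyclic or parabolic, so they are relatively quasiconvex. For any such tree action, the vertex stabilizers are relatively quasiconvex \cite{BW}, \cite[Proposition 5.2]{HH}. So $H(C)$ is relatively quasiconvex in $G_{D^+}$, and hence in $G$.

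(4) Let $Y$ be the $1$-skeleton of $X_C$. Modulo chains in $\partial X_C$, the boundary operator on $\ell^2$-chains of dimension two has the form $1-\Theta$ on $\ell^2(C)$, where $\Theta$ raises the level by one. For $|z|=1$, multiplying level $n$ by $z^n$ carries $\ker(1-\Theta)$ to $\ker(1-z\Theta)$. These eigenspaces are independent and have equal von Neumann dimension over $H(C)$, so they vanish. Hence $1-\Theta$ has dense image.

By rank--nullity, $Z(Y)$ is the closed span of $Z(\partial X_C)$ and the boundaries of $2$-cells. On a component of $\partial X_C$ with amenable stabilizer, $\ell^2$-cycles are limits of finite cycles. So we may take $\partial Y$ to be the union of the other components. Their stabilizers lie in members of $\cM_{k-1}$, as noted in (2).

Let $\Lambda_1<\Lambda$. Arbitrarily long segments of its generic leaves occur in tiles, below $\Sigma_r$. So there are $e\in C$ and a maximal subpath $w$ of $f(e)$ below $\Sigma_r$ whose tightened iterates contain translates of all segments of a generic leaf of $\Lambda_1$. Let $E$ be the stabilizer of the component of $\partial X_C$ containing $w$. This component contains the forward images of both endpoints of $w$, and $E$ acts cocompactly on it.

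If $E\cap F$ were trivial, the iterates of $w$ would have bounded length. So it is nontrivial. Suppose that a finite index subgroup $E_0\le E$ normalizes a finitely generated group $A_1\le A$ containing $E_0\cap F$. By cocompactness, the iterates of $w$ stay uniformly close to the minimal subtrees of $A_1$ in their levels. Then some $G$-conjugate of $A_1$ carries a generic leaf of $\Lambda_1$. This rules out cyclic $A_1$, so $E$ is nonamenable. By (N3), it also rules out $A_1=A\cap N$ with $N\in\cM(U)$ and $\Lambda_1\in U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generate}]
We show by induction on $r$ that the stabilizer of each component $D^+$ of $X^r$ is amenable or lies in a member of $\cQ$. It is cyclic for $r=0$, and it equals $K$ for the last $r$. We may assume that $\Sigma_r$ is irreducible and that $G_{D^+}$ is nonamenable.

Each vertex group of $S$ is amenable or lies in a member of $\cQ$. For the groups $G_D$ this is the induction hypothesis. The groups $G_C$ are block groups if $\Sigma_r$ is exponentially growing, and are infinite cyclic otherwise.

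Suppose that some vertex group lies in $Q\in\cQ$. An adjacent vertex group meets $Q$ in an infinite subgroup, and either lies in a member of $\cQ$ or is virtually abelian. By malnormality it lies in $Q$. So all vertex groups lie in $Q$. Then $G_{D^+}$ normalizes $Q$, and is contained in it.

It remains to rule out the case that no vertex group lies in a member of $\cQ$. Then all vertex groups are amenable, each $G_C$ is cyclic, and by hypothesis each $G_C$ has amenable commensurator in $G_{D^+}$. Adjacent vertex groups of rank one are commensurable. If all have rank one, then $G_{D^+}$ is such a commensurator, a contradiction.

So some vertex group has rank two. Two such groups joined by a path of rank one vertices are commensurable, since both have finite index subgroups in the amenable commensurator of a group $G_C$ on that path. Hence all rank two vertex groups are commensurable. Their intersections with $F$ are infinite cyclic and are commensurated by $G_{D^+}$. So the free group $G_{D^+}\cap F$ is cyclic and $G_{D^+}$ is amenable, again a contradiction.
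\end{proof}

\end{document}
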